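\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{problem}{Problem}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\reg}{\mathrm{reg}}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Conf}{Conf}

\begin{document}

\title{A numerical criterion for delineability in every fiber dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
R.~Chen proved that a finite flat morphism of real varieties has semi-algebraic continuous sections wherever its geometric fibers have constant cardinality. We extend this to all flat morphisms of affine varieties, with no condition on the dimension or the singularities of the fibers. Cardinality is replaced by finitely many counts of critical points on configuration spaces of the geometric fiber. Their constancy implies semi-algebraic local triviality over any real closed field. Over the complex numbers it is equivalent to the existence of Lipschitz isotopies. The configurations have exponentially many points in the fiber dimension, and we show that this is unavoidable for the equivalence.
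\end{abstract}
\maketitle

\section{Introduction}

\noindent\textbf{Background.} Cylindrical algebraic decomposition (c.a.d.) rests on a theorem of Collins \cite{Col75}: the real roots of a polynomial vary continuously as long as its degree and its number of distinct complex roots stay fixed. The main theorem of Chen \cite{Che23} puts this in geometric form. Let $X\subseteq\mathbb A^1_Y$ be closed, finite and free over a real variety $Y$. If the geometric fibers have constant cardinality on a connected semi-algebraic set $S$, then the real points of $X$ over $S$ are swept out by semi-algebraic continuous sections. So a number computed on each fiber separately, without using the order of the field, controls the real family.

\bigskip
\noindent\textbf{Challenge.} For fibers of positive dimension the obvious numbers fail. Consider the curve in $3$-space made of two conjugate lines and a conic,
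\[
\{x_2=ix_1,\ x_3=it\}\cup\{x_2=-ix_1,\ x_3=-it\}\cup\{x_1x_2=t,\ x_3=1\}.
\]
These curves form a flat real family. For $|t|<1$ they all have degree $4$ and Euler characteristic $2$. Yet no real section passes through the origin of the fiber $t=0$. A suitable invariant must notice when different parts of a fiber approach each other. It must also handle non-isolated singularities and behavior at infinity.

\bigskip
\noindent\textbf{Previous Results.} The strongest extension of Chen's theorem that we know is \cite{Che25}. There a flat morphism with finite geometric fibers of locally constant cardinality is shown to induce a covering map on real points. For higher-dimensional fibers, three kinds of results are available.
\begin{enumerate}
\item Triviality holds over the pieces of some partition of the base \cite{Har80}, even in the bi-Lipschitz sense \cite{Mos85,Val05}. The pieces are not described by invariants of the fibers.
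\item Zariski equisingularity implies triviality \cite{Var72,PP17}. This is a sufficient condition on iterated discriminants of chosen equations.
\item Whitney conditions along a given stratum are characterized by polar multiplicities of the total space \cite{Tei82}. Lipschitz equisingularity has a numerical description for curve germs \cite{PT69}. We know of no such description in arbitrary dimension.
\end{enumerate}

\bigskip
\noindent\textbf{Contribution.} To an algebraic set $V$ we attach integers $c_0(V),c_1(V),\dots$. The first is the degree. For $k\ge1$, $c_k(V)$ counts the critical configurations of $k$ points of $V$ for a general logarithmic potential. For finite $V$ these numbers depend only on $\#V$. Put $\kappa=2^{2d+1}$. For flat families with fibers of dimension at most $d$ we prove the following.
\begin{enumerate}
\item Constancy of $c_0,\dots,c_\kappa$ implies semi-algebraic local triviality of the real fibers (Theorem~\ref{main}). The case $d=0$ gives the section theorem of \cite{Che23} and the covering theorem of \cite{Che25}.
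\item Over $\CC$, this constancy is necessary and sufficient for the fibers to move by Lipschitz isotopies (Theorem~\ref{iff}).
\item In (2), $\kappa$ cannot be replaced by a subexponential function of $d$ (Theorem~\ref{sharp}).
\end{enumerate}

The proof has three steps. If $c_k$ is constant, any $k$ points of a fiber can follow the family while their mutual distances change at a bounded relative rate. A finiteness principle of Fefferman and Shvartsman passes from $\kappa$ points to all points at once. The resulting flows then produce a Whitney stratification that is submersive over the base.

\bigskip
\noindent\textbf{Assumptions.} We freely use basic semi-algebraic geometry \cite{BCR98,vdD98}, including Nash curve selection, neighborhood retractions and the Tarski--Seidenberg principle. We also use resolution of singularities and the constructibility results of \cite[\S9]{EGA}.

\bigskip
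\noindent\textbf{Structure of the paper.} Section~\ref{s2} gives the definitions and the main statements. Section~\ref{s3} collects tools. Section~\ref{s4} studies the counts in families, and Section~\ref{s5} proves the two main theorems. Section~\ref{s6} treats sharpness, related work and open questions.

\section{Problem Statement}\label{s2}

Let $R$ be a real closed field, $C=R[i]$, and let $\KK$ be $R$ or $C$. Varieties are quasi-projective schemes over a field and may be reducible or non-reduced. A \textbf{flat family} is a closed subscheme $X\subseteq\mathbb A^n_Y$ that is flat over a variety $Y$. Every flat morphism of affine varieties has this form. For $y\in Y(C)$ we write $X_y\subseteq C^n$ for the geometric fiber, regarded as an algebraic set without multiplicities. The set of smooth points of an algebraic set $V$, of all dimensions, is $V_\reg$.

\begin{definition}
Let $S\subseteq Y(\KK)$ be semi-algebraic. We call $X(\KK)$ \textbf{trivial} over $S$ if some semi-algebraic homeomorphism of $S\times\KK^n$ over $S$ carries a product $S\times F$ onto $X(\KK)\cap(S\times\KK^n)$. We call it a \textbf{bundle} over $S$ if it is trivial over each member of a finite open semi-algebraic cover of $S$.
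\end{definition}

A trivial family is a disjoint union of semi-algebraic continuous sections, one for each point of $F$. Triviality is therefore a form of delineability that makes sense for infinite fibers.

\begin{problem}
Find numerical invariants of the geometric fibers which, for finite fibers, amount to the cardinality, and whose constancy makes every flat family a bundle.
\end{problem}

Let $V\subseteq C^n$ be an algebraic set and $k\ge1$. Let $\Conf_k(V)$ be the smooth variety of tuples $x=(x_1,\dots,x_k)$ of distinct points of $V_\reg$. To such a tuple we attach the non-zero vectors
\[
(1,x_i)\in C^{n+1}\quad(1\le i\le k),\qquad x_i-x_j\in C^n\quad(1\le i<j\le k).
\]
A \textbf{frame} $\ell$ consists of one basis of linear forms on $C^{n+1}$ for each $i$, and one basis of linear forms on $C^n$ for each pair $i<j$. Evaluating the forms gives $m=k(n+1)+n\binom k2$ functions
\[
z_a=\ell_a(u_a(x)),\qquad a=1,\dots,m,
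\]
where $u_a(x)$ is the vector to which the form $\ell_a$ belongs.

\begin{definition}
Given a frame $\ell$ and $s\in C^m$, a configuration $x\in\Conf_k(V)$ is \textbf{critical} if no $z_a$ vanishes at $x$ and the form $\sum_a s_a\,dz_a/z_a$ vanishes on $T_x\Conf_k(V)$. The \textbf{count} $c_k(V)$ is the number of critical configurations for general $(\ell,s)$. We let $c_0(V)$ be the sum of the degrees of the irreducible components of $V$.
\end{definition}

The counts are finite by Lemma~\ref{general}. If $V$ consists of $N$ points, then $c_0(V)=N$ and $c_k(V)=N(N-1)\cdots(N-k+1)$ for $k\ge1$.

From now on the fibers have dimension at most $d$, and $\kappa=2^{2d+1}$.

\begin{theorem}[Constant Counts Imply Triviality]\label{main}
Let $X\subseteq\mathbb A^n_Y$ be a flat family over $\KK$. Let $S\subseteq Y(\KK)$ be a semi-algebraic set on which $c_0(X_y),\dots,c_\kappa(X_y)$ are constant. Then $X(\KK)$ is a bundle over $S$. It is trivial if $S$ is semi-algebraically contractible, for example a cell of a c.a.d.
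\end{theorem}

For $d=0$ and $\KK=R$, the hypothesis says that $\#X_y$ is constant, and the conclusion gives a covering of $S$. If also $n=1$ and $S$ is semi-algebraically connected, ordering the real fibers yields the global sections of \cite{Che23}. The morphisms in the covering theorem of \cite{Che25} are finite, as shown there, so locally on the base they are flat families in our sense.

For a map $v:\CC^n\to\CC^n$ put $\|v\|=|v(0)|+\Lip(v)$, where $\Lip$ is the Lipschitz constant. An \textbf{arc} in $S$ is the germ at $0$ of an analytic semi-algebraic map $y:[0,\varepsilon)\to S$. A \textbf{Lipschitz isotopy} along it is a family of homeomorphisms $h_t$ of $\CC^n$, for small $t\ge0$, such that for some constant $K$
\[
h_0=\id,\qquad h_t(X_{y(0)})=X_{y(t)},\qquad \|h_t-h_{t'}\|\le K|t-t'|.
\]

\begin{theorem}[Numerical Criterion for Lipschitz Isotopy]\label{iff}
Let $\KK$ be $\RR$ or $\CC$, let $X\subseteq\mathbb A^n_Y$ be a flat family over $\KK$, and let $S\subseteq Y(\KK)$ be connected and semi-algebraic. The following are equivalent.
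\begin{enumerate}
\item[(a)] $c_0(X_y),\dots,c_\kappa(X_y)$ are constant on $S$.
\item[(b)] $c_k(X_y)$ is constant on $S$ for every $k\ge0$.
\item[(c)] There is a Lipschitz isotopy along every arc in $S$.
\end{enumerate}
If $\KK=\RR$, the isotopies can be chosen to commute with complex conjugation.
\end{theorem}

Under (a), any two fibers over $S$ are thus related by an ambient bi-Lipschitz homeomorphism. For $\KK=\RR$ the same holds for their real parts.

\section{A Quick Review on Selections and Stratifications}\label{s3}

\subsection{Lipschitz Maps}

\begin{theorem}[{Fefferman--Shvartsman \cite[Theorem 1.1]{FS18}}]\label{FS}
Let $F$ assign to each point of a metric space $M$ a non-empty compact convex subset of a Euclidean space, of dimension at most $r$. Suppose that on each subset of $M$ with at most $2^{r+1}$ points, $F$ has a $K$-Lipschitz selection. Then $F$ has a $\gamma K$-Lipschitz selection on $M$, where $\gamma$ depends only on $r$.
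\end{theorem}

The case $r=0$ is trivial. We also need the following standard fact.
\begin{itemize}
\item[$(\dagger)$] A branched covering of degree one from a reduced analytic space to a complex manifold is an isomorphism. In particular, an injective holomorphic map from a reduced space of pure dimension $j$ to a $j$-dimensional manifold is an open embedding.
\end{itemize}

\begin{lemma}\label{small}
Let $h:\CC^n\to\CC^n$ satisfy $\Lip(h-\id)\le\varepsilon\le1/4$. Then $h$ is a homeomorphism, and it turns each secant by an angle at most $\arcsin\varepsilon$. If $h(V)=V'$ for algebraic sets $V,V'$, then $h(V_\reg)=V'_\reg$. Corresponding tangent spaces have the same dimension and are at distance $O(\varepsilon)$.
\end{lemma}
\begin{proof}
The contraction principle gives an inverse with $\Lip(h^{-1}-\id)\le1/3$. The assertion on secants is immediate. Let $x\in V_\reg$ and $T=T_xV$. Near $h(x)$, the set $V'$ has pure dimension $\dim T$, and its secants make an angle at most $\arcsin\varepsilon+o(1)$ with $T$. So it projects injectively to $T$, and it is smooth by $(\dagger)$. The bound on secants gives the bound on tangent spaces. The same argument applies to $h^{-1}$.
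\end{proof}

\subsection{Semi-algebraic Bundles}

A pair $(M,M')$ of disjoint manifolds satisfies \textbf{Whitney's condition (b)} at $x\in M'$ if, whenever $p_\nu\in M$ and $q_\nu\in M'$ tend to $x$, the angle between $p_\nu-q_\nu$ and $T_{p_\nu}M$ tends to $0$. This implies \textbf{condition (a)}: every limit of $T_{p_\nu}M$ contains $T_xM'$.

For smooth complex varieties, the points where (b) fails lie in a nowhere dense closed subvariety of $M'$ \cite{Whi65}. For semi-algebraic manifolds, (b) follows from \textbf{Verdier's condition}: locally, unit vectors of $T_qM'$ are at distance $O(|p-q|)$ from $T_pM$ \cite{Ver76}.

\begin{theorem}[Coste--Shiota \cite{CS95}]\label{CS}
Let a locally closed semi-algebraic set have a finite Whitney stratification by Nash manifolds. Let a Nash map to $\RR^p$ be proper on this set and submersive on each stratum. Then it has a semi-algebraic trivialization preserving the strata.
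\end{theorem}

The next lemma is the usual homotopy invariance of bundles, over any real closed field. Here a family over $B$ is a semi-algebraic subset of $B\times\KK^n$, and isomorphisms are ambient semi-algebraic homeomorphisms over $B$.

\begin{lemma}\label{homotopy}
The pull-backs of a bundle by semi-algebraically homotopic maps are isomorphic.
\end{lemma}
\begin{proof}
Consider a bundle over $B\times[0,1]$. Shrink a trivializing cover to a closed cover, and take a c.a.d.\ adapted to it. Over each cell $A\subseteq B$, the sections cut $A\times[0,1]$ into closed bands, each inside one trivializing open set. Extend the sections by a retraction to an open semi-algebraic neighborhood $O_A$ of $A$, so small that the bands keep this property. Gluing along the sections trivializes the bundle over $O_A\times[0,1]$.

Choose semi-algebraic continuous functions $\beta_A:B\to[0,1]$ supported in $O_A$, with $\max_A\beta_A=1$. Each map $(b,t)\mapsto(b,\max(t,\beta_A(b)))$ lifts to the bundle, isomorphically on fibers. The composite of these lifts covers $(b,t)\mapsto(b,1)$. So the bundle is pulled back from $B\times\{1\}$.
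\end{proof}

\section{Counting Critical Configurations}\label{s4}

In this section we work over $\CC$. The letter $K$ denotes constants that may change from line to line.

\begin{lemma}\label{general}
Let $V'\subseteq V_\reg$ be Zariski open and dense in $V$. Let $L(V,\ell)$ be the set of pairs $(x,s)$ with $x$ critical for $(\ell,s)$. Let $\overline L(V,\ell)$ be its closure in $\{x\in V^k: z_1\cdots z_m\ne0\}\times\CC^m$. For general $(\ell,s)$:
\begin{enumerate}
\item the fiber of $\overline L(V,\ell)$ over $s$ consists of finitely many non-degenerate critical configurations, with all entries in $V'$;
\item every component of $\Conf_k(V)$ contains one of them.
\end{enumerate}
\end{lemma}
\begin{proof}
The map $z=(z_1,\dots,z_m)$ is an embedding, and $L(V,\ell)$ is the conormal bundle of the part of its image in $(\CC^*)^m$. So $L(V,\ell)$ is smooth of pure dimension $m$. The points of $\overline L(V,\ell)$ with an entry outside $V'$ form a set of smaller dimension. The projection to $\CC^m$ is \'etale exactly at the non-degenerate critical configurations. Generic smoothness now gives (1).

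For (2), it suffices to make one configuration in a given component non-degenerate critical for one $(\ell,s)$, because it then persists for all nearby parameters. Take any configuration $x$ in the component. For each $i$, choose affine-linear functions $w_1,\dots,w_e$ vanishing at $x_i$ that are local coordinates on $V$. Let the basis attached to $i$ contain
\[
1+w_1,\ \dots,\ 1+w_e,\ 1-w_1-\dots-w_e,
\]
each with exponent $1$. Complete these to a frame with no $z_a$ vanishing at $x$, and give the other forms exponent $0$. Then $x$ is critical. The Hessian is the direct sum of the non-degenerate forms $-\sum w_b^2-(\sum w_b)^2$.
\end{proof}

Let $X$ be a flat family over a smooth irreducible variety $Y$. A point $x\in X_y$ is \textbf{simple} if $X_{\mathrm{red}}\to Y$ is smooth at $(y,x)$. Tangent spaces of $X$ always refer to $X_{\mathrm{red}}$. Fix $k\ge1$. There is a dense Zariski open set $Y^\circ\subseteq Y$ over which every point of $(X_y)_\reg$ is simple and $c_0(X_y)$, $c_k(X_y)$ take constant values $c_0$, $c_k$. We shrink $Y^\circ$ whenever necessary.

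\begin{lemma}[Semi-Continuity]\label{semi}
For every $y_0\in Y$ we have $c_0(X_{y_0})\le c_0$. If equality holds, then simple points are dense in $X_{y_0}$ and $c_k(X_{y_0})\le c_k$. In that case, for general $(\ell_0,s_0)$, the critical configurations of $X_{y_0}$ extend to distinct holomorphic branches $x(y,\ell,s)$ of non-degenerate critical configurations near $(y_0,\ell_0,s_0)$.
\end{lemma}
\begin{proof}
Let $V_j$ be the union of the $j$-dimensional components of $X_{y_0}$. Take a general linear map $\lambda:\CC^n\to\CC^j$ and a general $w\in\CC^j$. At each of the $\deg V_j$ points $x$ of $V_j\cap\lambda^{-1}(w)$, the scheme-theoretic fiber is Cohen--Macaulay. By flatness, $X$ is Cohen--Macaulay at $(y_0,x)$, hence of pure dimension $\dim Y+j$ near it. So $X_{\mathrm{red}}\to Y\times\CC^j$ is near $(y_0,x)$ a branched covering, of some degree $\mu_x\ge1$.

Counting preimages of a general nearby point shows that the $j$-dimensional part of a general fiber has degree at least $\sum_x\mu_x\ge\deg V_j$. This proves the first inequality. Equality forces all $\mu_x=1$, and then the points $x$ are simple by $(\dagger)$. They meet every component of $X_{y_0}$, and simplicity is a Zariski open condition.

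Now apply Lemma~\ref{general} with $V'$ the set of simple points. The implicit function theorem gives the branches, and hence $c_k(X_{y_0})\le c_k$.
\end{proof}

\begin{corollary}\label{level}
For a flat family over any variety $Y$, the function $y\mapsto(c_0(X_y),\dots,c_\kappa(X_y))$ has finitely many level sets, and they are Zariski locally closed.
\end{corollary}
\begin{proof}
The function is generically constant on each irreducible subvariety, so it is constructible. Apply Lemma~\ref{semi} to a resolution of such a subvariety. It shows that the function can only decrease lexicographically under specialization.
\end{proof}

The following estimate is the reason for introducing the counts. Choose \'etale coordinates $y_1,\dots,y_p$ near $y_0$, so that tangent vectors of $Y$ are elements $\eta\in\CC^p$.

\begin{theorem}[Moving $k$ Points]\label{move}
Suppose $c_0(X_{y_0})=c_0$ and $c_k(X_{y_0})=c_k$. Then there are a neighborhood $B$ of $y_0$ and a constant $K$ with the following property. For $y\in B\cap Y^\circ$, $\eta\in\CC^p$ and $x\in\Conf_k(X_y)$, there are $v_1,\dots,v_k\in\CC^n$ such that $(\eta,v_i)$ is tangent to $X$ at $(y,x_i)$ and
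\begin{equation}\label{estimate}
|v_i|\le K|\eta|(1+|x_i|),\qquad |v_i-v_j|\le K|\eta|\,|x_i-x_j|.
\end{equation}
\end{theorem}
\begin{proof}
Shrink $Y$ so that the coordinates are \'etale everywhere. The spaces $\Conf_k(X_y)$ form a variety $W$ that is smooth over $Y^\circ$. Fix $(\ell,s_0)$ general both for $X_{y_0}$ and for a general fiber. The open set $W'\subseteq W$ where no $z_a$ vanishes is dense. Put
\[
L=\{(y,x,s): y\in Y^\circ,\ (x,s)\in L(X_y,\ell)\}.
\]
This is a vector bundle over each component of $W'$, and it has pure dimension $p+m$. By Lemma~\ref{general}, every component of $L$ dominates $Y\times\CC^m$, and the total degree is $c_k$.

The form $\sum s_a\,dz_a/z_a$ on $L$ vanishes on the fibers of $L\to Y$. So there are regular functions $\tau_b$ on $L$, linear in $s$, with
\begin{equation}\label{tau}
\sum_a s_a\frac{dz_a}{z_a}=\sum_b\tau_b\,dy_b.
\end{equation}
Let $P$ be the characteristic polynomial of $\tau_b$ over the function field of $Y\times\CC^m$. We claim that its coefficients are regular along $\{y_0\}\times\CC^m$.

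First consider prime divisors of $Y\times\CC^m$ that dominate $Y$. Normalize $Y\times\CC^m$ in the function field of a component of $L$, and let $D$ be a prime divisor of this normalization that dominates $Y$. At a general point of $D$, the normalization is smooth and $D\to Y$ is a submersion. So $y_1,\dots,y_p$ extend to local coordinates, one of which is an equation $g$ of $D$. Write $z_a=g^{n_a}\epsilon_a$ with $\epsilon_a$ a holomorphic unit. Evaluating \eqref{tau} on $\partial/\partial y_b$ gives
\[
\tau_b=\sum_a s_a\,\frac{\partial\log\epsilon_a}{\partial y_b},
\]
which is holomorphic. Hence the coefficients of $P$ have no pole along a divisor dominating $Y$.

Every other prime divisor has the form $D'\times\CC^m$. If it meets $\{y_0\}\times\CC^m$, it contains $(y_0,s_0)$. Near that point Lemma~\ref{semi} gives $c_k$ holomorphic branches $x(y,s)$, which account for the whole degree. The roots of $P$ are therefore the holomorphic functions $\sum_a s_a\,\partial_{y_b}\log z_a(x(y,s))$. So such a divisor is not a pole either. Since $Y\times\CC^m$ is smooth, the claim follows.

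As every component of $L$ is dominant, $P(\tau_b)=0$ on all of $L$ over a neighborhood of $y_0$. Thus $\tau_b$ is bounded for $|s|\le1$ and $y$ in a small neighborhood $B$. By linearity, $|\sum_b\tau_b\eta_b|\le K|s||\eta|$ there.

Fix $(y,x)\in W'$ over $B$, and fix $\eta$. As $(\eta,v)$ runs through the tangent vectors of $W$ above $\eta$, the vectors $(dz_a(v)/z_a)_a$ fill an affine subspace of $\CC^m$. The linear forms that are constant on it are exactly the $s$ with $(y,x,s)\in L$, and their values are $\sum_b\tau_b\eta_b$. So its distance from the origin is at most $K|\eta|$. Hence some $v$ satisfies
\[
|dz_a(v)|\le K|\eta|\,|z_a|\qquad\text{for all }a.
\]
Since a frame consists of bases, this gives \eqref{estimate}. The result extends from $W'$ to $W$ by taking limits.
\end{proof}

\section{The Geometry of Families with Constant Counts}\label{s5}

In the first two subsections, $Y$ is a smooth irreducible complex variety on which $c_0,\dots,c_\kappa$ are constant, and $B$ is a small coordinate ball about an arbitrary point of $Y$. We may assume that the fibers are non-empty.

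\subsection{Lipschitz Flows}

\begin{lemma}\label{field}
There is a constant $K$ such that, for all $y\in B\cap Y^\circ$ and $\eta\in\CC^p$, some $v:\CC^n\to\CC^n$ with $\|v\|\le K|\eta|$ makes $(\eta,v(x))$ tangent to $X$ at every $x\in(X_y)_\reg$.
\end{lemma}
\begin{proof}
For $x\in(X_y)_\reg$ put
\[
F(x)=\{v\in\CC^n:(\eta,v)\in T_{(y,x)}X,\ |v|\le K|\eta|(1+|x|)\}.
\]
This set is compact and convex, of real dimension at most $2d$. Theorem~\ref{move} for $k=1,\dots,\kappa$ verifies the hypothesis of Theorem~\ref{FS}. Extend the resulting selection to $\CC^n$ by Kirszbraun's theorem. Near a fixed simple point of the central fiber, every $X_y$ has smooth points. The bound on $v$ at these points bounds $|v(0)|$.
\end{proof}

Let $y(t)=y+t\eta$, $0\le t\le1$, be a segment in $B\cap Y^\circ$. The fields with $\|v\|\le K|\eta|$ form a compact metrizable space under locally uniform convergence. The tangency condition is closed in $(t,v)$, because smooth points of these fibers are simple. So we can choose fields $v_t$ as in Lemma~\ref{field} that depend Borel measurably on $t$.

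The equation $\dot x=v_t(x)$ then has unique absolutely continuous solutions. Let $h_{t,t'}$ be its flow from time $t$ to time $t'$. Since $\|v\circ h\|\le\|v\|(1+\|h-\id\|)$, Gronwall's inequality gives
\begin{equation}\label{flow}
\|h_{t,t'}-\id\|\le K|\eta||t-t'|,\qquad \|h_{0,t}-h_{0,t'}\|\le K|\eta||t-t'|.
\end{equation}

\subsection{A Submersive Whitney Stratification}

We define closed algebraic sets $X=Z^d\supseteq\dots\supseteq Z^0\supseteq Z^{-1}=\varnothing$, and put $\Sigma^j=Z^j\setminus Z^{j-1}$. Suppose $Z^d,\dots,Z^j$ are given. Call $(y,x)\in Z^j$ \textbf{exceptional} if $x$ is not a smooth point of dimension $j$ of $Z^j_y$, or if it is one and (b) fails at $x$ for some pair $(\Sigma^i_y,Z^j_y)$ with $i>j$. Here $y\in Y^\circ$.

After shrinking $Y^\circ$, the exceptional set is constructible. Indeed, limits of secants and tangent spaces are described by a Zariski closure, and closure commutes with passage to a general fiber. Let $Z^{j-1}$ be the union of those components of the closure of the exceptional set that dominate $Y$. By Whitney's theorem its general fibers have dimension less than $j$. All components of every $Z^j$ dominate $Y$; for $j=d$ this follows from flatness.

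\begin{lemma}\label{transport}
For all $y,y'\in B$ there is a homeomorphism $h$ of $\CC^n$ with $\|h-\id\|\le K|y-y'|$ and $h(Z^j_y)=Z^j_{y'}$ for all $j$.
\end{lemma}
\begin{proof}
Take $B$ so small that Lemma~\ref{small} applies to all maps below. In each irreducible component $Z$ of each $Z^j$, choose a dense Zariski open set $Z'$ meeting no other component. We require $Z'$ to consist of simple points if $j=d$, and of exceptional points of $Z^{j+1}$ if $j<d$. Shrink $Y^\circ$ so that over it $Z_y$ has pure dimension $e=\dim Z-p$, the set $Z_y\setminus Z'_y$ has smaller dimension, and all exceptional points of $Z^{j+1}$ lie in $Z^j$.

We show by descending induction on $j$ that the flow over a segment in $B\cap Y^\circ$ preserves $Z^j$. First, a trajectory through a point of $Z'$ stays in $Z^j$, and hence in $Z$, for nearby times.
\begin{itemize}
\item For $j=d$, solve the differential equation within the manifold $Z'$ and use uniqueness.
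\item For $j<d$, use the induction hypothesis, \eqref{flow} and Lemma~\ref{small}. Failure to be smooth of a given dimension persists. Failure of (b) is witnessed by a positive limiting angle. In time $\delta$ this angle changes by $O(\delta)$, so that failure also persists for a short time.
\end{itemize}

Next, the pairs $(t,x)$ with $x\in Z_{y(t)}\setminus Z'_{y(t)}$ form a semi-algebraic set of real dimension at most $2e-1$. For fixed $t_0$, its image under the locally Lipschitz map $(t,x)\mapsto h_{t,t_0}(x)$ has zero $2e$-dimensional Hausdorff measure. So the trajectories starting from a dense subset of $Z_{y(t_0)}$ never meet $Z\setminus Z'$. For these, the set of times spent in $Z$ is open and closed. By continuity $h_{t_0,t}(Z_{y(t_0)})\subseteq Z_{y(t)}$, and reversing time gives equality. This completes the induction.

The complement of $Y^\circ$ has real codimension at least two. So any distinct $y,y'\in B\cap Y^\circ$ are joined in $B\cap Y^\circ$ by two segments of total length at most $2|y-y'|$. The lemma follows for such points.

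Finally, let $y_\nu\in B\cap Y^\circ$ converge to any $y\in B$. Every point of $Z^j_y$ is a limit of points of $Z^j$ over $Y^\circ$. Transporting these shows that it is a limit of points of $Z^j_{y_\nu}$. Since $Z^j$ is closed, $Z^j_{y_\nu}$ converges to $Z^j_y$. Approximating both $y$ and $y'$ and applying the Arzel\`a--Ascoli theorem gives the general case.
\end{proof}

\begin{theorem}\label{whitney}
The sets $\Sigma^j$, the complement of $X$ in $Y\times\CC^n$, and $Y\times\{\infty\}$ form a Whitney stratification of $Y\times(\CC^n\cup\{\infty\})$. Every stratum is submersive over $Y$.
\end{theorem}
\begin{proof}
Compare any fiber with nearby fibers over $Y^\circ$, using Lemmas~\ref{transport} and~\ref{small}. This shows that each $\Sigma^j_y$ is smooth of dimension $j$. It also shows that the limiting angles in (b) are arbitrarily small. So every fiber is Whitney stratified.

Let $(y_0,x_0)\in\Sigma^j$. By the same lemmas, the projection $\Sigma^j\to Y\times T_{x_0}\Sigma^j_{y_0}$ is injective near this point. The source has pure dimension $p+j$. By $(\dagger)$ it is locally a holomorphic graph, hence smooth over $Y$. Let $r$ be the local retraction onto this graph. It is Lipschitz and commutes with projection to $Y$.

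For any $y\in B$ and $\eta\in\CC^p$, apply Lemma~\ref{transport} to $y$ and $y+t\eta$. A limit point of $(h-\id)/t$ as $t\to0$ is a field $v$ such that
\begin{equation}\label{tangent}
\|v\|\le K|\eta|,\qquad(\eta,v(x))\text{ is tangent to the stratum through }(y,x).
\end{equation}

Now let $p_\nu\in\Sigma^i$ and $q_\nu\in\Sigma^j$ tend to $(y_0,x_0)$, with $i>j$ and $T_{p_\nu}\Sigma^i\to T$. Both $p_\nu-r(p_\nu)$ and $r(p_\nu)-q_\nu$ have length $O(|p_\nu-q_\nu|)$. So it suffices to show that $T$ contains the limiting directions of $p_\nu-r(p_\nu)$ and the space $T_{(y_0,x_0)}\Sigma^j$.

Transport the fiber containing $p_\nu$ and $r(p_\nu)$ to the fiber over $y_0$. Angles change by $o(1)$. Conditions (b) and (a) in that fiber show that $T$ contains those limiting directions and $T_{x_0}\Sigma^j_{y_0}$. For each $\eta$, evaluate the field \eqref{tangent} at $p_\nu$ and at $r(p_\nu)$. The two sequences have a common limit point, which is a vector above $\eta$ in $T\cap T_{(y_0,x_0)}\Sigma^j$. This proves (b).

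At infinity use the coordinate $\xi=x/|x|^2$. Since $|v(x)|\le K|\eta|(1+|x|)$, the field \eqref{tangent} has $\xi$-component $O(|\eta||\xi|)$. This is Verdier's condition along $Y\times\{\infty\}$.
\end{proof}

\subsection{Triviality over an Arbitrary Base}

\begin{proof}[Proof of Theorem~\ref{main}]
First let $R=\RR$. Suppose the counts are constant on all of $Y(\CC)$, and take $S=Y(\KK)$.

\emph{Smooth base.} Apply Theorem~\ref{whitney} to each component of $Y_\CC$. If $\KK=\RR$, the sets $Z^j$ are stable under conjugation by construction. The real points of the strata are Nash manifolds whose tangent spaces are the real parts of the complex ones. They inherit submersivity, condition (b), and Verdier's condition at infinity. The Nash manifold $Y(\KK)$ has a finite cover by open sets Nash diffeomorphic to Euclidean spaces \cite{Shi87}. Theorem~\ref{CS} shows that $X(\KK)$ is trivial over each of them.

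\emph{Singular base.} We may assume $Y$ reduced, and we use induction on $\dim Y$. Let $\rho:\widetilde Y\to Y$ be a resolution that is an isomorphism outside a closed subvariety $A$ of smaller dimension. From here on we consider only $\KK$-points. The family is a bundle over $A$ and over $Y\setminus A$, and its pull-back to $\widetilde Y$ is a bundle. It suffices to extend a trivialization over an open semi-algebraic set $O\subseteq A$ to a neighborhood of $O$ in $Y$.

Remove $A\setminus O$ from $Y$, and its preimage from $\widetilde Y$. Then $E=\rho^{-1}(O)$ is closed. Choose an open semi-algebraic neighborhood $N$ of $E$ with a semi-algebraic deformation retraction $r:N\to E$. By Lemma~\ref{homotopy} there is a trivialization $H$ over $N$, with the same model fiber as the trivialization $H^0$ pulled back from $O$ to $E$. Replace $H_y$ by $H_yH_{r(y)}^{-1}H^0_{r(y)}$. Then $H=H^0$ on $E$.

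Since $\rho$ is proper, $O'=Y\setminus\rho(\widetilde Y\setminus N)$ is an open neighborhood of $O$. The map $O\sqcup\rho^{-1}(O')\to O'$ is a proper surjection, and our trivializations are constant on its fibers. They descend, together with their inverses, to a semi-algebraic trivialization over $O'$.

\emph{General case.} We may assume $Y$ affine. By \cite[11.2.6]{EGA}, $X$ is the pull-back of a flat family over the spectrum $Y_0$ of a finitely generated $\QQ$-subalgebra of $\mathcal O(Y)$. The counts are unchanged by extensions and automorphisms of algebraically closed fields. By Corollary~\ref{level}, their level sets are therefore locally closed $\QQ$-subvarieties of $Y_0$. The set $S$ maps into one of them.

Over that subvariety we have proved the theorem for $R=\RR$. Its conclusion is witnessed by finitely many semi-algebraic sets and maps. The existence of witnesses of the same format is a first-order sentence with rational coefficients, so it holds over every $R$. Pulling back to $S$ shows that $X(\KK)$ is a bundle. The assertion on contractible $S$ follows from Lemma~\ref{homotopy}.
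\end{proof}

The proof also gives joint delineability of several polynomials in a block of variables.

\begin{corollary}
Let $Y$ be an affine $R$-variety and $f_1,\dots,f_q\in\mathcal O(Y)[x_1,\dots,x_n]$. Suppose no $f_i(y,\cdot)$ is the zero polynomial for $y\in Y(C)$. Let $X=V(f_1\cdots f_q)$ and $d=n-1$. If $c_0(X_y),\dots,c_\kappa(X_y)$ are constant on a cell $S\subseteq Y(R)$, then one semi-algebraic homeomorphism of $S\times R^n$ trivializes all sign conditions on $f_1,\dots,f_q$.
\end{corollary}
\begin{proof}
The hypersurface $X$ is flat over $Y$. Over a smooth complex base, $V(f_i)$ is the closure of a union of connected components of $\Sigma^{n-1}$. By the frontier property of Whitney stratifications, it is a union of connected components of strata. So $f_i$ has constant sign on each connected component of a real stratum, and Theorem~\ref{CS} preserves these components. Lemma~\ref{homotopy} and the last two steps of the preceding proof apply unchanged to a finite list of subsets.
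\end{proof}

\subsection{The Converse}

\begin{proof}[Proof of Theorem~\ref{iff}]
An arc is given by algebraic power series. So it extends to a morphism from a smooth complex algebraic curve $\Delta$, with $t$ as a local coordinate at a point $0$. We pull the family back to $\Delta$ and write $X_t$ for its fibers. Clearly (b) implies (a).

\emph{(a) implies (c).} The counts $c_0,\dots,c_\kappa$ are constant near $0\in\Delta$. Lemma~\ref{field} gives fields $v_t$ of bounded norm for small real $t>0$, which we choose measurably. If $\KK=\RR$, replace $v_t(x)$ by the average of $v_t(x)$ and $\overline{v_t(\bar x)}$. The flow is defined up to $t=0$ and satisfies \eqref{flow}. By the proof of Lemma~\ref{transport}, it preserves $X$ for positive times, and $X_t$ converges to $X_0$. So $h_t=h_{0,t}$ is the required isotopy.

\emph{(c) implies (b).} By curve selection it suffices to prove constancy along each arc. By Lemma~\ref{semi} it suffices to prove $c_k(X_t)\le c_k(X_0)$ for each $k\ge0$ and small $t>0$.

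We begin with $k=0$. Let $V_t$ be the $j$-dimensional part of $X_t$. By Lemma~\ref{small}, $h_t(V_0)=V_t$. A general linear map $\lambda:\CC^n\to\CC^j$ satisfies $|x|\le K(1+|\lambda(x)|)$ on $V_0$. The same holds on $V_t$, uniformly for small $t$. So $\lambda|_{V_t}$ is finite of degree $\deg V_t$. Its fibers near a general value $w$ lie near the $\deg V_0$ points of $V_0\cap\lambda^{-1}(w)$. Near each of these points $\lambda|_{V_t}$ is injective, by the bound on secants. Hence $\deg V_t\le\deg V_0$. Thus $c_0$ is constant, and simple points are dense in $X_0$.

Let $k\ge1$. The critical configurations form a finite unbranched covering of the complement of a hypersurface in $(t,\ell,s)$-space. Near $(0,\ell_0,s_0)$, with $(\ell_0,s_0)$ general, this hypersurface lies in $\{t=0\}$. So on each branch $x(t,\ell,s)$ we can write
\[
z_a=t^{w_a}\epsilon_a(t^{1/N},\ell,s),
\]
with $w_a\in\QQ$ and holomorphic units $\epsilon_a$. Consider the critical value
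\[
\Psi=\sum_a s_a\log z_a=\Big(\sum_a s_aw_a\Big)\log t+\sum_a s_a\log\epsilon_a.
\]
Its gradient with respect to the coefficients of $\ell_a$ is bounded as $t\to0$. Since $x$ is critical, this gradient is $s_au_a(x)/z_a$. Hence $|u_a(x)|\le K|z_a|$.

For small real $t>0$, limit points of the difference quotients of $h_{t'}h_t^{-1}$ at the entries of $x$ give vectors $v_i$ with $(1,v_i)$ tangent to $X$. They satisfy \eqref{estimate} with $\eta=1$, that is, $|du_a(v)|\le K|u_a(x)|$. Since $x$ is critical,
\[
\frac{\partial\Psi}{\partial t}=\sum_a s_a\frac{\ell_a(du_a(v))}{z_a},
\]
and this is bounded. Therefore $\sum s_aw_a=0$ for all $s$ near $s_0$, so all $w_a$ vanish.

Each branch thus converges to a tuple $x^0\in X_0^k$ at which no $z_a$ vanishes. The map $h_t^{-1}$ moves the entries of $x(t,\ell,s)$ and their tangent spaces by $O(t)$. Hence $(x^0,s)\in\overline L(X_0,\ell)$. By Lemma~\ref{general}, for general $(\ell,s)$ the tuple $x^0$ is a non-degenerate critical configuration with simple entries. By the implicit function theorem, it is the limit of only one branch. So $c_k(X_t)\le c_k(X_0)$.
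\end{proof}

\section{Analysis}\label{s6}

\subsection{The Number of Points}

\begin{theorem}\label{sharp}
For every large odd $n$ there are a flat family of hypersurfaces $X_t\subseteq\CC^n$ over the line and a point $t_0$ with these properties. All $c_k(X_t)$ with $k\le2^{n/2}/n^3$ are constant near $t_0$, but there is no Lipschitz isotopy along a non-constant arc starting at $t_0$.
\end{theorem}
\begin{proof}
Let $\mathcal F$ be a finite set of irreducible polynomials in $(t,x)$, each involving $x$. A \emph{lift at $t$} is a field $v$ on a ball in $x$-space such that $\partial_tf+d_xf(v)=0$ at the zeros of $f(t,\cdot)$, for every $f\in\mathcal F$. Call $t_0$ \emph{bad} if, for some fixed ball, the infimum of $\sup|v|+\Lip(v)$ over lifts tends to infinity as $t\to t_0$, $t\ne t_0$. For $\{x,\ x-t,\ x-t+1\}$, the values $0$ and $1$ are bad.

\emph{Squaring the number of bad values.} Let $\tilde f(t,\xi)$ be the homogenization of $f$ in $x$, with $\xi=(\xi_0,\dots,\xi_n)$. For $\lambda\ne0$ form the set
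\[
\mathcal F'=\{\xi_0,\dots,\xi_n\}\cup\{\tilde f(a,\xi),\ \tilde f(t-\lambda a,\xi):f\in\mathcal F\}
\]
in the $n+2$ fiber variables $(a,\xi)$. We claim that $t_0=\lambda a_0+b_0$ is bad for $\mathcal F'$ whenever $a_0$ and $b_0$ are bad for $\mathcal F$.

Otherwise there are lifts $(\alpha,v)$ on a ball about $(a_0,0)$, with uniform bounds, for a sequence $t\to t_0$, $t\neq t_0$. Write $t=\lambda a+b$ with $a_0\ne a\to a_0$ and $b_0\ne b\to b_0$. We have $v(a,0)=0$, since all $\xi_i$ belong to $\mathcal F'$. As $\varepsilon\to0$, the fields $v(a,\varepsilon\xi)/\varepsilon$ have a limit point $v^0$ on $\CC^{n+1}$ with the same Lipschitz bound. With $\alpha^0=\alpha(a,0)$, homogeneity gives
\[
\alpha^0\partial_t\tilde f+d_\xi\tilde f(v^0)=0,\qquad(1-\lambda\alpha^0)\partial_t\tilde f+d_\xi\tilde f(v^0)=0
\]
on the zeros of $\tilde f(a,\cdot)$ and of $\tilde f(b,\cdot)$, respectively. One of $\alpha^0$ and $1-\lambda\alpha^0$ has modulus at least $1/(1+|\lambda|)$. Divide by it, and subtract a multiple of the Euler field to obtain a field on $\{\xi_0=1\}$. This gives lifts for $\mathcal F$ at $a$ or at $b$, with uniform bounds on any fixed ball. That contradicts the badness of $a_0$ and $b_0$.

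Choose $\lambda$ so that the sums $\lambda a_0+b_0$ are distinct. After $r$ steps we have $n=2r+1$ and at least $2^{2^r}$ bad values. The square-free product $F$ of the polynomials has degree $D=2^{O(n)}$ and defines a flat family. By Lemma~\ref{field}, the counts $c_0,\dots,c_\kappa$ are not all constant near a bad value. By Theorem~\ref{iff}, no Lipschitz isotopy exists along a non-constant arc starting there.

\emph{Counting jumps.} For all but $O(D^2)$ values of $t$, the polynomial $F(t,\cdot)$ is square-free of full degree. For such $t$, the non-degenerate critical configurations are the non-degenerate solutions of a Lagrange system in $k(n+1)$ unknowns. Add one unknown inverting the Jacobian and all $z_a$. We obtain an affine variety that is \'etale over $(t,\ell,s)$-space. By B\'ezout's inequality its degree is at most $(Dnk)^{O(nk)}$.

Each unknown satisfies a non-zero polynomial equation over $\CC[t,\ell,s]$ of at most that total degree. Where the leading coefficients of these equations do not vanish, the variety is finite \'etale. So, apart from the $O(D^2)$ excluded values, $c_k$ can jump at $t_0$ only if $t-t_0$ divides a leading coefficient. In total, the counts with $k\le2^{n/2}/n^3$ jump at no more than $2^{O(2^{n/2}/n)}$ points. For large $n$ this is less than $2^{2^r}$, so some bad value is not among them.
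\end{proof}

\subsection{Connection to the Prior Work}

\subsubsection{Geometric fiber cardinality}
Each $c_k(V)$ is the number of geometric points of a zero-dimensional system over a field of rational functions in auxiliary parameters. In principle it can be computed by the Hermite quadratic forms used in \cite{Che23}. We make no claim of practical efficiency.

\subsubsection{Maximum likelihood degrees}
For $k\ge1$, $c_k(V)$ is a maximum likelihood degree in the sense of \cite{CHKS06}. For smooth very affine varieties such numbers are signed Euler characteristics \cite{Huh13}. Their variation in families is studied in \cite{Est13,TW24,MH25}. The likelihood equations together with a covector on the base, as in \eqref{tau}, appear in \cite{MH25}. What matters here is to apply them to configurations of points, which lets us work only with smooth points of the fibers.

\subsubsection{Lipschitz equisingularity}
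Trivializing a family by Lipschitz vector fields goes back to Mostowski \cite{Mos85}. With generic flatness, Theorem~\ref{iff} recovers his finiteness theorem for bi-Lipschitz types in complex algebraic families, without Lipschitz stratifications. Gaffney \cite{Gaf10} studies infinitesimal Lipschitz conditions on pairs of points through integral dependence. Theorem~\ref{move} concerns a condition of this kind on $k$ points. The principle that maps nearly preserving secants control Whitney's conditions has a non-archimedean counterpart in \cite{Hal14}.

\subsection{Future Work}

Our semi-algebraic trivializations and our Lipschitz isotopies come from different constructions. We do not know whether constant counts always give a trivialization with both properties. The least number of points needed in Theorem~\ref{iff} is also undetermined: our bounds are roughly $2^{d/2}$ and $2^{2d+1}$.

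\end{document}
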